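\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Theorem}{Main Result}
\newtheorem{Cor}{Main Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill\hphantom{.}\nobreak\hfill$\Box$}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bL}{\mathbf{L}}

\begin{document}

\title{On hyperbolic actions of isotropic algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
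We classify the non-elementary actions on Gromov hyperbolic spaces of the isotropic simple algebraic groups over an arbitrary field, considered as abstract groups. They correspond to the absolute values of the field for which the group has rank one over the completion. As applications we find all hyperbolic structures on $\SL_2(K)$, and show that most simple Lie groups of rank one have only one non-elementary action, even if continuity is not required.
\end{abstract}

\section{Introduction}

Gromov's hyperbolic spaces (\cite{Gro}) put trees and symmetric spaces of rank one on a common footing. A basic problem about them is to classify the isometric actions of a given group on all such spaces (see \cite{ABO} and \cite{OO}). Answers are known for many lattices of higher rank, and for continuous actions of simple groups over local fields.

The rational points of a simple algebraic group over an arbitrary field come with no topology and no measure. They do have some evident actions, one for each absolute value of the field over whose completion the group has rank one. The question is whether there are any others. For actions on trees this goes back to Tits (\cite{Tit}). We answer it for all hyperbolic spaces, all isotropic groups and all fields: every non-elementary action produces such an absolute value, which determines the distances in an orbit up to a scale factor and a bounded error.

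The method is taken from Struyve's classification of the epimorphisms of spherical Moufang buildings (\cite{Str}). There no valuation is given in advance either. One singles out the root elations which descend under the epimorphism. The interplay with the opposite root group forces these to form a valuation ring, and the $\mu$-maps then describe the other root groups by norm functions. We ask instead how far a root element moves a point of the hyperbolic space. The subgroups of \cite{Str} become approximate subgroups, and the valuation becomes an absolute value, which may be archimedean.

The statements are collected in Section~\ref{section:main}. Anisotropic groups have no root groups, and they remain out of reach of this method.

\section{Preliminaries}

We write $A\lesssim B$ if $A\leq B+C$ for a constant $C$, and $A\approx B$ if $A\lesssim B$ and $B\lesssim A$. The constant may depend on the group, on the action and on choices fixed beforehand, but not on the variables in the formula. The value $-\infty$ is allowed.

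\subsection{Hyperbolic spaces}\label{section:hyp}

A \emph{hyperbolic space} is a geodesic metric space $(X,d)$, not necessarily proper, in which
\begin{equation}\label{eq:four}
d(x_1,x_2)+d(x_3,x_4)\lesssim\max\{d(x_1,x_3)+d(x_2,x_4),\ d(x_1,x_4)+d(x_2,x_3)\}.
\end{equation}
We fix a point $o\in X$ and denote by $(x|y)$ the Gromov product at $o$, extended as usual to $X\cup\partial X$. All actions are by isometries. The \emph{limit set} of a group consists of the accumulation points in $\partial X$ of an orbit. A loxodromic isometry fixes exactly two points of $\partial X$.

Each action of a group has one of the following five types (\cite[\S 8.2]{Gro}, \cite[\S 3]{CCMT}).
\begin{itemize}
\item \emph{Bounded}: the orbits are bounded.
\item \emph{Horocyclic}: the orbits are unbounded and no element is loxodromic. The group then fixes exactly one point of $\partial X$, which is its only limit point.
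\item \emph{Lineal}: there is a loxodromic element, and there are two limit points.
\item \emph{Focal}: there is a loxodromic element, the limit set is infinite, and exactly one point of $\partial X$ is fixed.
\item \emph{General type}: there are two loxodromic elements without a common fixed point. The group then contains a nonabelian free group.
\end{itemize}
The last two types are called \emph{non-elementary}. They are the actions with more than two limit points, and this only depends on the function $g\mapsto d(o,go)$ up to a bounded error. A group fixing two points of $\partial X$ is elementary.

A \emph{length function} on a group $H$ is a function $\ell:H\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\leq\ell(g)+\ell(h)$. We call it \emph{hyperbolic} if the pseudo-metric $\ell(g^{-1}h)$ satisfies (\ref{eq:four}). The injective hull of a metric space satisfying (\ref{eq:four}) is a hyperbolic space, and isometric actions extend to it. This gives the next lemma.

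\begin{lemma}[\cite{Lan}, Prop. 1.3 and \S 3]\label{lemma:hull}
If $\ell$ is a hyperbolic length function on $H$, then $H$ acts on a hyperbolic space in such a way that $d(o,go)=\ell(g)$. \qed
\end{lemma}

\subsubsection{Heights}\label{section:heights}

Fix $\xi\in\partial X$. For $x,y\in X\cup\partial X$ different from $\xi$ we put
$$k(x,y):=(x|\xi)+(y|\xi)-(x|y),$$
and for $x\in X$ we put $h(x):=k(x,x)$. In the upper half-plane with $\xi=\infty$, these measure the logarithmic height of the top of the geodesic from $x$ to $y$, and that of $x$. The following facts are standard (\cite[Ch. 3]{BuS}, \cite[\S 3]{CCMT}).
\begin{itemize}
\item[(K1)] For $x,y\in X$ one has $d(x,y)=2k(x,y)-h(x)-h(y)$ and $k(x,y)\gtrsim h(x)$.
\item[(K2)] One has $k(x,z)\lesssim\max\{k(x,y),k(y,z)\}$. Moreover $k(x,y)=-\infty$ if and only if $x=y\in\partial X$.
\item[(K3)] There is a homogeneous quasimorphism $\beta$ on the stabilizer of $\xi$ such that $k(gx,gy)\approx k(x,y)+\beta(g)$. An element $g$ of this stabilizer is loxodromic if and only if $\beta(g)\neq0$.
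\end{itemize}
Like every homogeneous quasimorphism, $\beta$ is invariant under conjugation and is a homomorphism on solvable subgroups.

Given a second point $\eta\in\partial X$, put $n(g):=k(\eta,g\eta)$ for $g$ fixing $\xi$. So $n(g)=-\infty$ exactly when $g$ fixes $\eta$. Suppose that $g$ and $g'$ fix $\xi$ and are not loxodromic, and that $z$ fixes both $\xi$ and $\eta$. Then (K2) and (K3) give
\begin{equation}\label{eq:n}
\begin{gathered}
n(gg')\lesssim\max\{n(g),n(g')\},\qquad n(g^{-1})\approx n(g),\\
n(zgz^{-1})\approx n(g)+\beta(z).
\end{gathered}
\end{equation}

\subsection{Isotropic groups}\label{section:groups}

Throughout, $K$ is an infinite field of any characteristic, and $\bG$ is an absolutely almost simple $K$-group which is isotropic. Boldface letters denote algebraic groups, and the corresponding plain letters their groups of $K$-points. We let $G^+$ be the normal subgroup of $G$ generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups. The facts below can be found in \cite{BT65}, \cite[\S 6]{BT73} and \cite[App. C.2]{CGP}.

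Let $\bS$ be a maximal split torus, $\bZ$ its centralizer, $\bP=\bZ\bU$ a minimal parabolic subgroup and $\bU^-$ the radical opposite to $\bU$. Let $\bQ=\bL\bR$ be a proper parabolic $K$-subgroup, with Levi factor $\bL\supseteq\bS$, unipotent radical $\bR$ and opposite radical $\bR^-$. Then
\begin{equation}\label{eq:gen}
G^+=\langle R,R^-\rangle\qquad\mbox{and}\qquad G=R\,R^-R\,L.
\end{equation}
(For the second equality, note that for $g\in G$ the elements $r\in\bR$ with $r^{-1}g\in\bR^-\bQ$ form a nonempty open set, and that $R$ is dense in $\bR$.) The group $R$ is nilpotent. It is a product of finitely many root groups $U_a$, and $R^-$ is a product of the corresponding $U_{-a}$.

We put $\bU_{2a}=1$ if $2a$ is not a root. The quotient $U_a/U_{2a}$ is a $K$-vector space, on which $Z$ acts as it does on the root space of $a$. The torus $\bS$ acts on $\bU_a$ through the character $a$. This defines \emph{dilations} $u\mapsto t\cdot_au$ of $U_a$, which are polynomial in $t\in K$ and induce the scalar multiplication on $U_a/U_{2a}$.

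For $u\in U_a\setminus\{1\}$ there are unique $u',u''\in U_{-a}$ such that
$$\mu(u):=u'uu''$$
normalizes $\bS$. This \emph{$\mu$-map} induces the reflection in $a$, and so it conjugates $U_a$ to $U_{-a}$. Let $a^\vee$ be the coroot of $a$. Conjugating by an element of $\bS(\overline K)$ on which $a$ takes the value $t\in K^\times$, one finds
\begin{equation}\label{eq:mu}
\mu(t\cdot_au)=a^\vee(t)\mu(u),\qquad (t\cdot_au)''=t^{-1}\cdot_{-a}u''.
\end{equation}
In particular $a^\vee(K^\times)\leq G^+$.

\subsubsection{Groups of rank one}\label{section:rankone}

Suppose that the $K$-rank is one, so that $U=U_a$ for a root $a$. We put $e:=2$ if $2a$ is a root and $e:=1$ otherwise. The Lie algebra is graded as $\fg=\fg_{-e}\oplus\dots\oplus\fg_e$, where $\bS$ acts on $\fg_j$ by $ja$. We fix one $\mu$-map $w$ and define $z_u\in Z\cap G^+$ by
$$\mu(u)=z_uw\qquad(u\in U\setminus\{1\}).$$
The Bruhat decomposition reads $G=P\sqcup PwU$.

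Choose elements $b_i\in U$ lifting a basis of $U/U_{2a}$, and a basis $(s_j)$ of $U_{2a}$. The formula
\begin{equation}\label{eq:coord}
u=\prod_i(t_i\cdot_ab_i)\prod_j(r_j\cdot_{2a}s_j)
\end{equation}
identifies $\bU$ with an affine space, with coordinates $t_i$ and $r_j$. If $K$ or an extension of it carries an absolute value, we put $|u|:=\max\{|t_i|,|r_j|^{1/2}\}$, and $|v|:=|w^{-1}vw|$ for $v$ in $\bU^-$. Then $|t\cdot_au|=|t||u|$. A regular function which is homogeneous of degree $i$ for the dilations is bounded by a multiple of $|u|^i$. Applied to the group law this yields
\begin{equation}\label{eq:gauge}
\log|u_1u_2|\lesssim\max\{\log|u_1|,\log|u_2|\},\qquad\log|u^{-1}|\approx\log|u|.
\end{equation}

\subsection{Places}

A \emph{place} $\nu$ of $K$ is an equivalence class of nontrivial absolute values, archimedean or not. We denote the completion by $K_\nu$, and call $\nu$ \emph{admissible} if $\bG$ has rank one over $K_\nu$. Using the maximum norm in some basis of $\fg$ and the associated operator norm, we define a length function on $\bG(K_\nu)$ by
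$$\ell_\nu(g):=\log\max\{\|\Ad\,g\|,\|\Ad\,g^{-1}\|\}.$$
Up to a positive factor and a bounded error it only depends on $\nu$. For an admissible archimedean place it is, in the same sense, the displacement of a point of the symmetric space.

Places will be recognized by the following criterion.

\begin{lemma}[\cite{Art}, Ch. 1]\label{lemma:artin}
Let $\theta:K^\times\to\R$ be a homomorphism, and put $\theta(0):=-\infty$. If $\theta(t+t')\lesssim\max\{\theta(t),\theta(t')\}$, then $\theta$ is a positive multiple of the logarithm of a (possibly trivial) absolute value. \qed
\end{lemma}

\subsection{Known results on hyperbolic actions}

Tits showed in \cite{Tit} how actions of isotropic simple groups on trees are tied to valuations. The use of $\mu$-maps to measure root elements is due to Bruhat and Tits (\cite{BrT}). That Chevalley groups of higher rank have no actions of general type is known from arguments with commuting root groups (see \cite{KN} and \cite{BFG}), and Section~\ref{section:first} is in the same spirit.

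In rank one and for general hyperbolic spaces, the classifications known to us start from a locally compact group or a valued field. Continuous actions of locally compact groups are treated in \cite{CCMT}, and continuous actions of $\SL_2$ over a valued field appear in \cite{DS}. Haettel proved that lattices in simple groups of higher rank only have elementary actions (\cite{Hae}). Bader, Caprace, Furman and Sisto classified the actions of irreducible lattices in products with factors of rank one (\cite{BCFS}). This covers $S$-arithmetic groups, but it has no counterpart over a field such as $\mathbb{Q}(t)$.

For abstract fields, Osin and Oyakawa proved that the actions of general type of $\SL_2(K)$, with $K$ countable of characteristic zero, are classifiable in the sense of descriptive set theory (\cite{OO}). The first Main Corollary below lists these actions, for every infinite field.

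\section{Statement of the main results and corollaries}\label{section:main}

In the first two Main Results, $\Gamma$ is any group with $G^+\leq\Gamma\leq G$. It acts on a hyperbolic space $X$, and we assume that the action of $G^+$ is non-elementary. Nothing else is required of the action.

\begin{Theorem}
The action of $G^+$ is of general type, $\bG$ has $K$-rank one, and there is a $\Gamma$-equivariant injection of $G/P$ into $\partial X$.
\end{Theorem}

The classification consists of the next two statements.

\begin{Theorem}
There are an admissible place $\nu$ of $K$ and a constant $\kappa>0$ such that
$$d(o,go)\approx\kappa\,\ell_\nu(g)\qquad\mbox{for all }g\in\Gamma.$$
\end{Theorem}

\begin{Theorem}
For each admissible place $\nu$, the group $G$ acts on a hyperbolic space with $d(o,go)=\ell_\nu(g)$, and $G^+$ is non-elementary in this action. If $\nu'$ is a different place, then some subset of $G^+$ is bounded for $\ell_{\nu'}$ and unbounded for $\ell_\nu$. In particular the place in the second Main Result is unique.
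\end{Theorem}

A \emph{hyperbolic structure} on a group is a cobounded action on a hyperbolic space, up to equivariant quasi-isometry. These structures are partially ordered by domination (\cite{ABO}).

\begin{Cor}
If $\SL_2(K)$ acts on a hyperbolic space with a loxodromic element, then $d(o,go)\approx\kappa\,\ell_\nu(g)$ for a unique place $\nu$ and some $\kappa>0$. The nontrivial hyperbolic structures on $\SL_2(K)$ are pairwise incomparable and correspond bijectively to the places of $K$. They are the actions on the hyperbolic plane, on hyperbolic $3$-space or on the tree of $\SL_2(K_\nu)$, according as $\nu$ is real, complex or non-archimedean.
\end{Cor}

\begin{Cor}
Suppose that $K$ is complete at a place $\nu_0$, and that $\bG$ has absolute rank at least two. Then every non-elementary action of the abstract group $G^+$ satisfies $d(o,go)\approx\kappa\,\ell_{\nu_0}(g)$ for some $\kappa>0$.
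\end{Cor}

The second corollary applies to $\mathrm{SO}(m,1)^\circ$ for $m\geq4$, to $\mathrm{SU}(m,1)$ and $\mathrm{Sp}(m,1)$ for $m\geq2$, and to $\mathsf{F}_4^{-20}$. By the first corollary its conclusion fails for $\SL_2(\R)$ and $\SL_2(\mathbb{C})$.

\begin{rem}\rm
If $\Gamma$ acts with general type, then the limit set of its normal subgroup $G^+$ is empty or infinite. So the Main Results apply unless $G^+$ has bounded orbits.
\end{rem}

\section{Proof of the first Main Result}\label{section:first}

\subsection{Unipotent radicals}

Let $\bQ=\bL\bR$ be a proper parabolic subgroup as in Section~\ref{section:groups}.

\begin{lemma}\label{lemma:nolox}
In any action of $G^+$ on a hyperbolic space, no element of $R$ is loxodromic.
\end{lemma}
\proof
In positive characteristic $R$ is a torsion group, so let the characteristic be zero. Suppose that $R$ contains a loxodromic element. Being nilpotent, $R$ is lineal or focal. Its normalizer $Q\cap G^+$ preserves its two limit points in the first case, and its fixed point in the second. So there is a point $\xi\in\partial X$ which is fixed by all squares in $Q\cap G^+$. These squares include the elements of the divisible group $R$, and the elements $a^\vee(4)$.

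Together these elements generate a solvable group, on which the function $\beta$ of (K3) is a homomorphism. The element $a^\vee(4)$ acts on $U_a/U_{2a}$ and on $U_{2a}$ by scalars different from $1$. Hence $R$ lies in the commutator subgroup, and $\beta$ vanishes on $R$. This contradicts (K3). \qed

\begin{lemma}\label{lemma:horo}
If $G^+$ is non-elementary, then $R$ is horocyclic.
\end{lemma}
\proof
By the previous lemma we only have to exclude that $R$ is bounded. If it is, then so is $R^-$, because $U_{-a}$ is conjugate to $U_a$ in $G^+$. Say that the elements of $R\cup R^-$ move $o$ by at most $\rho$. For $l\in L\cap G^+$ they also move $lo$ by at most $\rho$, since $l$ normalizes $R$ and $R^-$. By (\ref{eq:gen}), each point of the orbit $G^+o$ lies within $3\rho$ of such a point $lo$. So it is moved by at most $7\rho$.

It follows that $R$ and $R^-$, and hence $G^+$, fix the limit set of $G^+$ pointwise. This is impossible, as $G^+$ contains a loxodromic element and has more than two limit points. \qed

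\subsection{Fixed points at infinity}

\begin{prop}\label{prop:general}
The group $G^+$ has no focal action.
\end{prop}
\proof
Suppose that $G^+$ is focal, with fixed point $\xi$. The function $\beta$ is unbounded on $G^+$, and it vanishes on $U$ and $U^-$ by Lemma~\ref{lemma:nolox}. By (\ref{eq:gen}) there is a $z\in Z\cap G^+$ with $\beta(z)>0$. Let $\eta$ be the second fixed point of $z$, and define $n$ as in Section~\ref{section:heights}.

We claim that every root group $U_a$ fixes $\eta$. Treating $2a$ first, we may assume that $U_{2a}$ does. Then $n$ is a function on the vector space $M:=U_a/U_{2a}$, of dimension $q$ say. The group $a^\vee(K^\times)$ commutes with $z$, so it fixes $\eta$. It is inverted by a $\mu$-map, so $\beta$ vanishes on it. As $a^\vee(t)$ acts on $M$ by $t^2$, we obtain from (\ref{eq:n}) that
$$n(\pm t^2x)\approx n(x)\qquad(x\in M,\ t\in K^\times).$$

Let $y:=z^{2N}$ with $N\geq1$. As an operator on $M$, it is a root of a monic polynomial of degree $q$ whose coefficients are differences of two squares. Indeed, if the characteristic is not two then every scalar is such a difference. In characteristic two one squares the coefficients of the characteristic polynomial of $z^N$. So $y^qx$ is a sum of at most $2q$ vectors $\pm t^2y^ix$ with $0\leq i<q$. Now (\ref{eq:n}) yields
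$$n(x)+q\beta(y)\lesssim n(x)+(q-1)\beta(y),$$
with a constant independent of $N$. Since $\beta(y)=2N\beta(z)$ is arbitrarily large, we must have $n(x)=-\infty$. This proves the claim. Hence $G^+$ fixes both $\xi$ and $\eta$, and is elementary, a contradiction. \qed

\subsection{Conclusion}

By Proposition~\ref{prop:general} the action of $G^+$ is of general type. By Lemma~\ref{lemma:horo} the group $U$ has a unique fixed point $\xi_\infty\in\partial X$. If $\bQ\supseteq\bP$ is a proper parabolic subgroup, then $R\leq U$. So $\xi_\infty$ is the unique fixed point of $R$ as well, and it is fixed by $Q\cap\Gamma$.

If the $K$-rank were at least two, then for each simple root $a$ some such $Q$ would contain $U_{-a}$. These root groups generate $G^+$ together with $U$, so $G^+$ would fix $\xi_\infty$. Therefore the rank is one.

The set $G/P$ is then the set of proper parabolic $K$-subgroups, and $G^+$ is transitive on it. We send each of them to the fixed point of its unipotent radical. This map is $\Gamma$-equivariant. Two distinct parabolic subgroups are opposite, so their radicals generate $G^+$ and cannot have the same fixed point. This proves the first Main Result.

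\section{Root groups over a completion}\label{section:complete}

In this section we compute $\ell_\nu$ for an admissible place $\nu$; no action is involved. Put $F:=K_\nu$. The rank of $\bG$ is one over $K$ and over $F$, so the notation of Section~\ref{section:rankone} applies to both fields. A set of $F$-points of an affine variety is \emph{bounded} if each regular function is bounded on it. We fix $t_0\in K$ with $|t_0|>1$.

\subsection{The centralizer of the torus}

Let $\chi(z)$ be the determinant of $\Ad\,z$ on $\fg_e$. We define a homomorphism $\lambda:\bZ(F)\to\R$ by
$$\lambda(z):=\frac{\log|\chi(z)|}{e\dim\fg_e},$$
so that $\lambda(a^\vee(t))=2\log|t|$.

\begin{lemma}\label{lemma:Z}
For $z\in\bZ(F)$ and nonzero $Y\in\fg_j\otimes F$ one has
$$\log\|(\Ad\,z)Y\|\approx\log\|Y\|+j\lambda(z).$$
\end{lemma}
\proof
This is exact for $z$ in $a^\vee(F^\times)$. Multiplying $z$ by a power of $a^\vee(t_0)$, we may assume that $\lambda(z)$ lies in a fixed bounded interval. It suffices to see that such elements form a bounded set.

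The group $\bZ/\bS$ is reductive and anisotropic over $F$, so its group of $F$-points is bounded. For archimedean $F$ this is classical, and otherwise it is the theorem of Bruhat, Tits and Rousseau (see \cite{Pra}). The homomorphism $\bZ\to(\bZ/\bS)\times\mathbb{G}_m$ with second component $\chi$ is a finite morphism. Preimages of bounded sets under a finite morphism are bounded, and the lemma follows. \qed

\subsection{Opposite root groups}

\begin{lemma}\label{lemma:opp}
For $u\in\bU(F)\setminus\{1\}$ one has
$$\lambda(z_u)\approx2\log|u|\qquad\mbox{and}\qquad\log|u''|\lesssim-\log|u|.$$
\end{lemma}
\proof
By (\ref{eq:mu}) it suffices to show that $z_u$ and $u''$ stay in bounded sets when $|t_0|^{-1}\leq|u|\leq1$. Suppose not, and take a sequence $(u_m)$ of such elements along which some regular function of $z_u$ or of $u''$ tends to infinity.

Let ${}^*F$ be an ultrapower of $F$ for a nonprincipal ultrafilter on $\mathbb{N}$. The bounded sequences form a valuation ring $\cO$ of ${}^*F$ which contains $F$. Let $E$ be its residue field. The ring $\cO$ is Henselian. For non-archimedean $F$ this holds because it is a coarsening of the Henselian valuation ring of ${}^*F$. For archimedean $F$ it holds because ${}^*F$ is algebraically closed, or is real closed with $\cO$ convex.

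We claim that $\bG$ has rank one over $E$. The proper parabolic subgroups of $\bG$ whose dimension differs from that of $\bP$ form a smooth $F$-scheme of finite type (\cite[Exp. XXVI]{SGA}). It has a point over an extension of $F$ if and only if the rank over that extension exceeds one. A point over $E$ would lift to $\cO$ by Hensel's lemma. This would give a point over ${}^*F$, and hence one over $F$. The claim follows.

The sequence $(u_m)$ defines a point of $\bU(\cO)$ whose image in $\bU(E)$ is not the identity. By the Bruhat decomposition over $E$, this image lies in the open subscheme $\bU^-\bZ w\bU^-$ of $\bG$, which is isomorphic to $\bU^-\times\bZ\times\bU^-$. As $\cO$ is a local ring, $(u_m)$ is an $\cO$-point of this open subscheme. Its three components are given by $u'^{-1}$, $z_u$ and $u''^{-1}$. So every regular function of these takes a value in $\cO$, against the choice of the sequence. \qed

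\begin{lemma}\label{lemma:iwasawa}
There is a constant $C$ with the following property. Each $g\in\bG(F)$ can be written as $p\omega$, where $p\in\bP(F)$ and $\omega$ belongs to the bounded set
$$\Omega:=\{wu\mid u\in\bU(F),\ |u|\leq1\}\cup\{v\in\bU^-(F)\mid |v|\leq C\}.$$
If $g\in G$, then one can take $p\in P$, and $\omega$ in $wU$ or in $U^-$.
\end{lemma}
\proof
By the Bruhat decomposition we may assume that $g=wu$ with $|u|>1$. Then
$$g=(wu'^{-1}w^{-1})\,(w\mu(u))\,u''^{-1}.$$
The first two factors lie in $\bP(F)$, and the third is bounded by Lemma~\ref{lemma:opp}. All factors are defined over $K$ if $g$ is. \qed

\subsection{The length function}

\begin{prop}\label{prop:length}
For $z_1,z_2\in\bZ(F)$ and $u\in\bU(F)$ one has
$$\tfrac1e\,\ell_\nu(z_1^{-1}uz_2)\approx2\max\{\lambda(z_1),\lambda(z_2),\log|u|\}-\lambda(z_1)-\lambda(z_2).$$
\end{prop}
\proof
For $u=1$ this is Lemma~\ref{lemma:Z}, so let $u\neq1$. The block of $\Ad\,u$ from $\fg_j$ to $\fg_{j+i}$ vanishes for $i<0$, is the identity for $i=0$, and is homogeneous of degree $i$ in $u$. By Lemma~\ref{lemma:Z}, the logarithm of the norm of the corresponding block of $\Ad(z_1^{-1}uz_2)$ is
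$$\lesssim j\lambda(z_2)+i\log|u|-(j+i)\lambda(z_1).$$
This bound is linear in $(j,i)$, which ranges over a triangle with vertices $(e,0)$, $(-e,0)$ and $(-e,2e)$. Its maximum is attained at a vertex, and equals $e$ times the right-hand side in the statement.

At the three vertices the bound is sharp up to a constant. For the first two this is Lemma~\ref{lemma:Z}. For the third, note that $\bU^-$ acts trivially on $\fg_{-e}$ and on the top quotient $\fg/\bigoplus_{j<e}\fg_j$. So the block of $\Ad\,u$ from $\fg_{-e}$ to $\fg_e$ equals that of $\Ad\,\mu(u)=\Ad(z_uw)$, and Lemmas~\ref{lemma:Z} and~\ref{lemma:opp} apply.

By (\ref{eq:gauge}), the inverse $z_2^{-1}u^{-1}z_1$ satisfies the same estimate. \qed

\section{Proof of the second Main Result}\label{section:second}

\textbf{Sketch of proof.}
The action defines a function $n$ on the root group $U$. Following \cite[\S 7]{Str}, we compare it with the opposite root group by means of the $\mu$-maps, and read off an absolute value (Sections~\ref{section:mumaps} and~\ref{section:abs}). At that stage $n$ is only bounded from above in terms of the absolute value. This suffices to pass to the completion, where the first Main Result shows that the place is admissible (Section~\ref{section:adm}). The lower bound then follows from Section~\ref{section:complete}.

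\subsection{Setting}

By the first Main Result the $K$-rank is one. Let $\xi_\infty$ and $\xi_0$ be the fixed points of $U$ and $U^-$. Both are fixed by $Z\cap\Gamma$, and they are exchanged by the $\mu$-maps. We define $k$, $h$, $\beta$ and $n$ as in Section~\ref{section:heights}, with $\xi=\xi_\infty$ and $\eta=\xi_0$. Since $G/P$ injects into $\partial X$, the value $n(u)$ is finite for $u\in U\setminus\{1\}$. By Lemma~\ref{lemma:nolox} the relations (\ref{eq:n}) hold on $U$. We write $\ell(g):=d(o,go)$.

\begin{lemma}\label{lemma:dist}
For $u\in U$ and $z\in Z\cap\Gamma$ one has
$$\ell(uz)\approx2\max\{0,\beta(z),n(u)\}-\beta(z).$$
\end{lemma}
\proof
Put $x:=uzo$. We have $h(o)=0\approx k(o,\xi_0)$, so (K3) gives $h(x)\approx\beta(z)\approx k(x,u\xi_0)$. Applying (K2) along $o,\xi_0,u\xi_0,x$ we find
$$k(o,x)\lesssim\max\{0,n(u),\beta(z)\}.$$
Conversely, $k(o,x)\gtrsim\max\{0,\beta(z)\}$ by (K1). Applying (K2) along $\xi_0,o,x,u\xi_0$ then gives $n(u)\lesssim k(o,x)$. The formula now follows from (K1). \qed

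\subsection{Action of the $\mu$-maps}\label{section:mumaps}

\begin{lemma}\label{lemma:mu}
For $u\in U\setminus\{1\}$ one has $2n(u)\approx\beta(z_u)$.
\end{lemma}
\proof
For $\zeta\in\partial X\setminus\{\xi_0,\xi_\infty\}$ put $\pi(\zeta):=k(\xi_0,\zeta)$, so that
$$\pi(\zeta)\approx(\zeta|\xi_\infty)-(\zeta|\xi_0).$$
The fixed isometry $w$ exchanges $\xi_0$ and $\xi_\infty$, and it changes Gromov products by a bounded amount. So $\pi(w\zeta)\approx-\pi(\zeta)$. Together with (K3) this gives
\begin{equation}\label{eq:reflect}
\pi(\mu(u)\zeta)+\pi(\zeta)\approx\beta(z_u).
\end{equation}
For $v\in U^-\setminus\{1\}$ it also gives $\pi(v\xi_\infty)\approx-n(w^{-1}vw)$. Hence $\pi(v\xi_\infty)\approx\pi(v^{-1}\xi_\infty)$ by (\ref{eq:n}).

The element $\mu(u)=u'uu''$ and its inverse map $\xi_0$ to $\xi_\infty$, while $u'$ and $u''$ fix $\xi_0$. Therefore
$$u'^{-1}\xi_\infty=u\xi_0\qquad\mbox{and}\qquad u''\xi_\infty=u^{-1}\xi_0.$$
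It follows that $\pi(u'\xi_\infty)\approx n(u)\approx\pi(u''^{-1}\xi_\infty)$. As $\mu(u)$ maps $u''^{-1}\xi_\infty$ to $u'\xi_\infty$, the lemma is a special case of (\ref{eq:reflect}). \qed

\subsection{The absolute value}\label{section:abs}

The function $\theta(t):=\frac12\beta(a^\vee(t))$ is a homomorphism $K^\times\to\R$. We put $\theta(0):=-\infty$. If $e=2$, then $a^\vee=2\,(2a)^\vee$. So Lemma~\ref{lemma:mu} and (\ref{eq:mu}) yield, for $u\in U$ and $s\in U_{ea}$,
\begin{equation}\label{eq:scale}
n(t\cdot_au)\approx n(u)+\theta(t),\qquad n(t\cdot_{ea}s)\approx n(s)+\tfrac1e\theta(t).
\end{equation}
Fix $s\in U_{ea}\setminus\{1\}$. The map $t\mapsto t\cdot_{ea}s$ is additive, so (\ref{eq:n}) and (\ref{eq:scale})  give
$$\theta(t+t')\lesssim\max\{\theta(t),\theta(t')\}.$$
By Lemma~\ref{lemma:artin} we can rescale the metric of $X$ in such a way that $\theta(t)=\log|t|$ for an absolute value of $K$.

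\begin{lemma}\label{lemma:upper}
This absolute value is nontrivial. For $u\in U$ and $z\in Z\cap\Gamma$ one has
$$n(u)\lesssim\log|u|\qquad\mbox{and}\qquad\beta(z)\lesssim\tfrac1e\log\|\Ad\,z|_{\fg_e}\|.$$
\end{lemma}
\proof
The first inequality follows by applying (\ref{eq:n}) and (\ref{eq:scale}) to the product (\ref{eq:coord}), which has a fixed number of factors. If the absolute value were trivial, then $n$ would be bounded from above. By Lemma~\ref{lemma:dist} the group $U$ would be bounded, contradicting Lemma~\ref{lemma:horo}.

For the fixed element $s$ we have $\beta(z)\approx n(zsz^{-1})\lesssim\log|zsz^{-1}|$. Since $Z$ acts on $U_{ea}$ as it does on $\fg_e$, this is the second inequality. \qed

Let $\nu$ be the place of this absolute value, and put $F:=K_\nu$.

\subsection{Passing to the completion}\label{section:adm}

\begin{prop}\label{prop:adm}
The place $\nu$ is admissible.
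\end{prop}
\proof
The big cell $\bU^-\bZ\bU$ is open in $\bG$. So an element $\gamma\in\Gamma$ which is close enough to the identity in $\bG(F)$ is a product $vzu$ of elements $v\in U^-$, $z\in Z\cap\Gamma$ and $u\in U$, which are close to the identity as well. By Lemma~\ref{lemma:upper}, applied also to $z^{-1}$ and to $w^{-1}vw$, and by Lemma~\ref{lemma:dist}, the values of $\ell$ on these factors are bounded. Hence there is a constant $C$ such that $\ell(\gamma)\leq C$ for all $\gamma\in\Gamma$ in some neighborhood of the identity.

Let $\widehat\Gamma$ be the closure of $\Gamma$ in $\bG(F)$. We put $\hat\ell(1):=0$, and for the other elements $g\in\widehat\Gamma$ we put
$$\hat\ell(g):=\inf_W\ \sup_{\gamma\in W\cap\Gamma}\ell(\gamma),$$
where $W$ runs over the neighborhoods of $g$. By the previous paragraph $\hat\ell(g)$ is finite, and $|\hat\ell(g)-\ell(\gamma)|\leq C$ for all $\gamma\in\Gamma$ close enough to $g$.

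The function $\hat\ell$ is symmetric. It is subadditive, because an element of $\Gamma$ close to $gg'$ is a product of elements of $\Gamma$ close to $g$ and to $g'$. Approximating four elements of $\widehat\Gamma$ by elements of $\Gamma$ shows that (\ref{eq:four}) holds. So $\hat\ell$ is a hyperbolic length function, and Lemma~\ref{lemma:hull} provides an action of $\widehat\Gamma$ on a hyperbolic space. The subgroup $G^+$ is still non-elementary in this action, since $\hat\ell\approx\ell$ on $\Gamma$.

By (\ref{eq:coord}), the group $\widehat\Gamma$ contains $\bU(F)$ and $\bU^-(F)$. By (\ref{eq:gen}), applied over $F$, these generate $\bG(F)^+$. This group contains $G^+$, so it is non-elementary. The first Main Result, applied over $F$, shows that $\bG$ has $F$-rank one. \qed

\subsection{Conclusion}

The results of Section~\ref{section:complete} are now available. Lemmas~\ref{lemma:upper} and~\ref{lemma:Z} give $\beta(z)\lesssim\lambda(z)$ for $z\in Z\cap\Gamma$. Applying this to $z^{-1}$ too, we get $\beta(z)\approx\lambda(z)$. Lemmas~\ref{lemma:mu} and~\ref{lemma:opp} then yield
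$$2n(u)\approx\beta(z_u)\approx\lambda(z_u)\approx2\log|u|\qquad(u\in U\setminus\{1\}).$$
Comparing Lemma~\ref{lemma:dist} with Proposition~\ref{prop:length}, we see that $\ell(p)\approx\frac1e\ell_\nu(p)$ for $p\in P\cap\Gamma$.

Write an arbitrary $g\in\Gamma$ as $p\omega$ according to Lemma~\ref{lemma:iwasawa}. Then $\omega\in G^+$, so $p\in P\cap\Gamma$. The value $\ell_\nu(\omega)$ is bounded, and so is $\ell(\omega)$ by Lemmas~\ref{lemma:dist} and~\ref{lemma:upper}. Hence
$$\ell(g)\approx\ell(p)\approx\tfrac1e\ell_\nu(p)\approx\tfrac1e\ell_\nu(g).$$
Undoing the rescaling of the metric, we obtain the second Main Result.

\section{Proof of the third Main Result and the Main Corollaries}

\subsection{Construction of the action}

Let $\nu$ be an admissible place. We show that $\ell_\nu$ is hyperbolic. The computation is the one for the hyperbolic cone of Bonk and Schramm (\cite[\S 7]{BoS}).

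By Lemma~\ref{lemma:iwasawa}, every element of $G$ is at bounded distance from an element of $P$. So it suffices to check (\ref{eq:four}) for elements $x_i=u_iz_i$ of $P$, where $1\leq i\leq4$. Put
$$m_{ij}:=\max\{\lambda(z_i),\lambda(z_j),\log|u_i^{-1}u_j|\}.$$
By Proposition~\ref{prop:length} we have
$$\tfrac1e\ell_\nu(x_i^{-1}x_j)\approx2m_{ij}-\lambda(z_i)-\lambda(z_j).$$
By (\ref{eq:gauge}) we have $m_{ij}\approx m_{ji}$ and $m_{il}\lesssim\max\{m_{ij},m_{jl}\}$. By symmetry we may assume that $m_{13}$ is the least of $m_{13},m_{14},m_{23},m_{24}$. Then $m_{12}\lesssim m_{23}$ and $m_{34}\lesssim m_{14}$. Adding these two inequalities proves (\ref{eq:four}), as the terms $\lambda(z_i)$ are the same on both sides. Lemma~\ref{lemma:hull} now provides the action.

Take $g:=a^\vee(t_0)$ and $u\in U\setminus\{1\}$, both in $G^+$, and put $\tau:=e\lambda(g)>0$. By Proposition~\ref{prop:length}, the three points $g^mo$, $g^{-m}o$ and $ug^{-m}o$ are at distance $\approx m\tau$ from $o$, and at distance $\approx2m\tau$ from each other. So $g$ is loxodromic, and as $m\to\infty$ these points converge to three distinct points of the boundary. Hence $G^+$ is non-elementary.

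\subsection{Different places}

Let $\nu'\neq\nu$ be another place. By weak approximation there is a sequence $(t_m)$ in $K$ which tends to infinity at $\nu$ and is bounded at $\nu'$. Take $u\in U\setminus\{1\}$. The matrix entries of $\Ad(t_m\cdot_au)$ and of its inverse are polynomials in $t_m$, so $\ell_{\nu'}$ is bounded on the elements $t_m\cdot_au$. By Proposition~\ref{prop:length}, $\ell_\nu$ is unbounded on them. This completes the proof of the third Main Result.

\subsection{The first Main Corollary}

For $\bG=\SL_2$ every place is admissible, and $G=G^+=UU^-UU^-$. Suppose that $G$ has a lineal action. Being perfect, $G$ fixes both limit points. The function $\beta$ belonging to one of them vanishes on $U$ and $U^-$ by Lemma~\ref{lemma:nolox}. So it is bounded on $G$, and therefore zero, which is a contradiction. Thus an action with a loxodromic element is non-elementary, and the Main Results apply to it.

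A horocyclic action is never cobounded (\cite[\S 3]{CCMT}). So each nontrivial hyperbolic structure has a loxodromic element, and it is determined by its place. Conversely, $\SL_2(K)$ is dense in $\SL_2(K_\nu)$. It therefore acts coboundedly on the hyperbolic plane, $3$-space or tree attached to $\nu$, with displacement proportional to $\ell_\nu$ up to a bounded error. Different places give incomparable structures by the third Main Result.

\subsection{The second Main Corollary}

By the second Main Result it suffices to show that no place $\nu\neq\nu_0$ is admissible. We use a classical argument of F.~K.~Schmidt.

Let $K'$ be a finite separable extension of $K$ which splits $\bG$, and let $f$ be the minimal polynomial of a primitive element. By weak approximation there is a monic $f_1\in K[T]$ of the same degree which is close to $f$ at $\nu_0$, and close at $\nu$ to a polynomial with distinct roots in $K$. Since $K$ is complete at $\nu_0$, the first condition gives $K[T]/(f_1)\cong K'$. (This is Krasner's lemma, and it is evident if $K$ is $\R$ or $\mathbb{C}$.) Simple roots persist under small perturbations over a complete field, so the second condition gives a root of $f_1$ in $K_\nu$.

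Hence $K'$ embeds in $K_\nu$, and the rank of $\bG$ over $K_\nu$ equals its absolute rank. This is at least two, so $\nu$ is not admissible.

\end{document}
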